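\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem*{MainThm}{Main Theorem}
\newtheorem*{LowThm}{Low Dimension Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Tr}{\mathrm{tr}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\uSO}{\widetilde{\mathrm{SO}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
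\newcommand{\lf}{\mathfrak{l}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\gl}{\mathfrak{gl}}

\begin{document}

\title[Isometric actions of simple Lie groups]{On finite volume manifolds with isometric actions of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{57S20, 53C50, 53C24, 22F10}
\keywords{Pseudo-Riemannian manifolds, affine connections, simple Lie groups, Zimmer program}

\begin{abstract}
Let $G$ be a simple Lie group with finite center and real rank at least $2$, acting isometrically with a dense orbit on a smooth pseudo-Riemannian manifold $M$ of finite volume. We prove that $M$ is finitely covered by an open conull subset of a double coset space $K\backslash H/\Gamma$, and by the whole space when $M$ is compact or complete. No assumption is made on dimension, irreducibility or analyticity, and the metric can be replaced by a connection and a volume. For $\uSO_0(p,q)$, in every rank, we also extend a theorem of \'Olafsson and Quiroga-Barranco to smooth manifolds and, when $p+q\geq10$, to the optimal range of dimensions.
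\end{abstract}

\maketitle

\section*{Introduction}
\noindent
Let $G$ be a connected non-compact simple Lie group. The standard $G$-actions with an invariant finite volume and an invariant geometric structure take place on spaces $K\backslash H/\Gamma$. Here $\Gamma$ is a lattice in a Lie group $H$, and $K$ is a compact subgroup that centralizes the image of $G$. Since the work of Gromov \cite{Gromov} and Zimmer \cite{Zimmer-ICM} it has been expected that, under suitable conditions, there are essentially no others.

\'Olafsson and Quiroga-Barranco \cite{OQ} confirmed this for isometric actions of $\uSO_0(p,q)$ with a dense orbit, when the manifold is analytic, complete, weakly irreducible and of dimension $n(n+1)/2$, where $n=p+q$. Other groups were treated in \cite{OQ-U,Q-G2,QR,Q-local}, again for analytic manifolds of low dimension. The earlier paper \cite{Q-Annals} restricts the signature instead. In higher rank, Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} obtain a double coset model from partial hyperbolicity and accessibility. Recently, Rodriguez Hertz and Wang \cite{RHW} proved that an analytic action of a higher rank lattice on a closed manifold, with an ergodic invariant volume, is algebraic on an open conull set. They need no geometric structure. Without one, the examples of Katok and Lewis \cite{KL} (see also \cite{BF}) rule out a global conclusion.

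Our main result gives the global conclusion in higher rank, for smooth manifolds of any dimension.

\begin{MainThm}
Let $G$ be a connected simple Lie group with finite center and real rank at least $2$, acting smoothly and with a dense orbit on a connected manifold $M$ of positive dimension. Suppose that $G$ preserves a pseudo-Riemannian metric of finite volume or, more generally, an affine connection and a smooth finite volume. Then there exist:
\begin{itemize}
\item[(1)] a connected Lie group $H$, a lattice $\Gamma\subset H$ and a compact subgroup $K\subset H$,
\item[(2)] a homomorphism $\widetilde G\to H$ whose image centralizes $K$ and acts ergodically on $H/\Gamma$, and
\item[(3)] an open, invariant and conull subset $\widehat M\subset K\backslash H/\Gamma$, over which $K$ acts freely, and a smooth equivariant finite covering $\widehat M\to M$.
\end{itemize}
The connection and all $G$-invariant tensor fields, in particular the metric, are induced by $H$-invariant ones on $K\backslash H$. If $M$ is compact or geodesically complete, then $\widehat M=K\backslash H/\Gamma$.
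\end{MainThm}

In general $\widehat M$ can be a proper subset: delete a closed $\SL(3,\R)$-orbit from $\SL(4,\R)/\SL(4,\Z)$. Suspension gives the corresponding result for lattices.

\begin{Cor}
Let $\Lambda$ be a lattice in such a group $G$, acting smoothly and with a dense orbit on a closed connected manifold $N$, and preserving a connection and a smooth volume. Then $N$ is finitely covered by a double coset space, on which a finite index subgroup of the preimage of $\Lambda$ in $\widetilde G$ acts by affine maps that lift the given action.
\end{Cor}

The Main Theorem fails for $\SO_0(n,1)$ (Remark~\ref{remark-rank-one}). The next result has no restriction on rank or center, and contains the main theorem of \cite{OQ}. As there, weakly irreducible means that the restricted holonomy group preserves no proper non-zero non-degenerate subspace.

\begin{LowThm}
Let $G=\uSO_0(p,q)$, with $p,q\geq1$, $n=p+q\geq4$ and $(p,q)\neq(2,2)$. Let $G$ act isometrically with a dense orbit on a smooth, connected, weakly irreducible pseudo-Riemannian manifold $M$ of finite volume, which is compact or complete. Suppose that $v=\dim(M)-\dim(G)$ is positive, and that
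\[
v\leq n,\qquad\text{or}\qquad n\geq10\ \text{ and }\ v<2n.
\]
Then $v=n$, and there is an equivariant covering $H/\Gamma\to M$ of degree at most $2$, where $H$ is $\uSO_0(p+1,q)$ or $\uSO_0(p,q+1)$ and $\Gamma$ is a lattice. After rescaling along the orbits and their normal bundle, the metric is the one given by the Killing form of $H$. For $(p,q)=(3,1)$ the factor along the orbits may be complex.
\end{LowThm}

The bound $2n$ is optimal (Remark~\ref{remark-sharp}), and the orthogonality hypothesis of \cite{OQ} for $(3,1)$ is not needed for the covering. Outside these dimensions we do not treat groups with infinite center. For $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$ we have only the conditional statement in Remark~\ref{remark-rank-one}.

The proof of the Main Theorem starts in Section~\ref{section-frames}, where cocycle superrigidity lifts part of the volume to a bundle of frames over Gromov's open dense set. Zimmer \cite{Zimmer-homogeneous} combined such a lift with Ratner's theorem. Our bundle is only locally a Lie group, so Section~\ref{section-measures} proves a local substitute for that theorem. Section~\ref{section-proof} produces a compact reduction of the frame bundle over an open set and shows that this set has no boundary. Section~\ref{section-low} treats $\uSO_0(p,q)$. The Appendix contains a lemma that frees superrigidity from its integrability hypothesis, which we need when $M$ is not compact.

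\section{Actions of simple Lie groups and the frame bundle}
\label{section-frames}
\noindent
From now on we replace $G$ by its universal cover. For $X\in\g$, the vector field induced by $X$ is denoted by $X^*$. We will often use the following forms of the Borel density theorem \cite[Chapter~3]{Zimmer-book} and of the Mautner phenomenon \cite{Moore}.

\begin{lemma}\label{lemma-Borel}
Let $G$ be non-compact and simple, acting on a probability space and preserving the measure.
\begin{enumerate}
\item An equivariant measurable map into a finite dimensional $G$-module, or into one of its Grassmannians, takes $G$-fixed values almost everywhere. In particular, it is essentially constant if the action is ergodic.
\item If $G$ is ergodic, so is $\exp(X)$ for every $X\neq0$ such that $\ad(X)$ is nilpotent or diagonalizable over $\R$.
\end{enumerate}
\end{lemma}

Fix unipotent one-parameter subgroups $u^1,\dots,u^k$ that generate $G$. A point of a $G$-manifold is \emph{generic} for a probability measure $\nu$ if, along each $u^i$, its forward time averages of compactly supported continuous functions converge to their $\nu$-integrals. If $\nu$ is invariant and ergodic, then $\nu$-almost every point is generic for $\nu$.

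Let $G$ act with a dense orbit on a connected $d$-manifold $M$, preserving a smooth positive density $\vol$ of finite mass and a connection $\nabla$. We may assume that $\nabla$ is torsion free, since removing the torsion changes $\nabla$ by an invariant tensor and keeps the geodesics. Let $\pr:F\to M$ be the frame bundle. The canonical form and the connection form define a $G$-invariant parallelism $\omega:TF\to\R^d\oplus\gl(d,\R)$. We write $\tilde\xi=\omega^{-1}(\xi)$.

The next lemma is a form of Gromov's open-dense theorem \cite{Gromov}. The proof is Singer's \cite{Singer}.

\begin{lemma}\label{lemma-P}
There are a $\GL(d,\R)$-module $E$, an equivariant $G$-invariant smooth map $\Phi:F\to E$ and a vector $w_0\in E$, with stabilizer $L$, such that:
\begin{enumerate}
\item $P=\Phi^{-1}(w_0)$ is a principal $L$-bundle over an open dense set $U\subset M$;
\item $\zz=\omega(T_pP)$ does not depend on $p\in P$, and the fields $\tilde\xi|_P$, $\xi\in\zz$, form a Lie algebra.
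\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi_i=(R,\nabla R,\dots,\nabla^iR)$, as a function on $F$, where $R$ is the curvature. Let $f_0$ be a frame at a point with dense orbit. The stabilizers of the vectors $\Phi_i(f_0)$ form a decreasing sequence of algebraic groups, so those for some $i$ and $i+1$ agree. Put $\Phi=\Phi_{i+1}$ and $w_0=\Phi(f_0)$. The image of $\Phi$ lies in the closure of the orbit of $w_0$, and this orbit is open in its closure. This gives (1).

Over $U$, the level sets of $\Phi_i$ and $\Phi$ through $f_0$ coincide, so $T_pP=\ker d_p\Phi_i$. The derivative of $\Phi_i$ along $\tilde\xi$ is determined by $\xi$ and $\Phi$, so $\zz$ is constant. By the structure equations, the brackets of the fields $\tilde\xi$ have coefficients determined by $R$, which is constant on $P$.
\end{proof}

We give $\zz$ the bracket of these fields. The Lie algebra $\lf$ of $L$ is the vertical subalgebra of $\zz$. We write $pe^\xi$ for the time one flow of $\tilde\xi$ on $P$, and $D_\xi$ for its domain, which is open and may be a proper subset.

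A representation $\pi:G\to\GL(d,\R)$ defines a \emph{twisted action} $g*f=gf\pi(g)^{-1}$ on $F$, which still covers the action on $M$. If $\pi(G)\subset L$, it preserves $P$ and
\begin{equation}\label{eq-twist}
g*(pe^\xi)=(g*p)e^{\pi(g)\xi},\qquad g*(pl)=(g*p)\,\pi(g)l\pi(g)^{-1}\quad(l\in L).
\end{equation}

We now look for a measure invariant under a twisted action. Let $G_0$ be the group of real points of the simply connected algebraic group with Lie algebra $\g$. Assume that it has real rank at least $2$, and let $\Lambda\subset G_0$ be a cocompact lattice. We use Zimmer's cocycle superrigidity \cite{Zimmer-book} in the form given by Fisher and Margulis.

\begin{theorem}[\cite{FM}]\label{thm-FM}
Let $\alpha$ be a measurable cocycle with values in a real algebraic group, over an ergodic probability preserving action of $\Lambda$. Suppose that either
\begin{enumerate}
\item[(a)] the algebraic hull of $\alpha$ is reductive, or
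\item[(b)] $\log^+\|\alpha(\gamma,\cdot)\|$ is integrable for every $\gamma\in\Lambda$.
\end{enumerate}
Then $\alpha$ is cohomologous to $\pi(\gamma)c(\gamma,x)$, where $\pi$ is a continuous homomorphism of $G_0$ and $c$ takes values in a compact group that centralizes $\pi(G_0)$.
\end{theorem}

Case (b) is the superrigidity theorem for lattices in Section~1 of \cite{FM}. Case (a) is their Theorem~3.16, applied to the induced action.

\begin{proposition}\label{prop-superrigidity}
The conclusion of Theorem~\ref{thm-FM} holds for every measurable cocycle.
\end{proposition}
\begin{proof}
Let $S$ be the algebraic hull, and suppose that its unipotent radical $N$ is non-trivial. Write $S'=S/[N,N]=S_1\ltimes V$, with $S_1$ reductive and $V\neq0$ a vector group. The projected cocycle $\alpha'$ has hull $S'$. By (a) we may assume that the $S_1$-component of $\alpha'(\gamma,\cdot)$ is bounded for each $\gamma$. By Lemma~\ref{lemma-tails}, conjugation by a map into $V$ makes $\alpha'$ satisfy (b). So $\alpha'$ is cohomologous to a cocycle into a subgroup of $S'$ with reductive Zariski closure, a contradiction. Hence (a) applies to $\alpha$.
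\end{proof}

\begin{proposition}\label{prop-lift}
Under the hypotheses of the Main Theorem, there are a homomorphism $\pi:G\to L$ and a probability measure $\mu$ on $P$, invariant under the twisted action, whose projection to $M$ is absolutely continuous.
\end{proposition}
\begin{proof}
The center acts through a finite group $Z$, which acts freely on an open conull set $M'$. The group $G_0$ acts on $M'/Z$. Let $\bar\nu$ be an ergodic component of the volume carried by $U\cap M'$. Its image in $M'/Z$ is $\Lambda$-ergodic, by Moore's theorem. Apply Proposition~\ref{prop-superrigidity} to the derivative cocycle. In the resulting framing, the product of this image with the Haar measure of the compact group is invariant under the twisted action of $\Lambda$. Averaging over $G_0/\Lambda$ makes it $G_0$-invariant. The fiber product with $\bar\nu$ is then a probability measure $\nu$ on $F$ that projects to $\bar\nu$ and is invariant under the twisted action of $G$. We may take $\nu$ ergodic.

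Since $\Phi(g*f)=\pi(g)\Phi(f)$, Lemma~\ref{lemma-Borel} shows that $\Phi$ is $\nu$-almost everywhere equal to a $\pi(G)$-fixed vector in the orbit of $w_0$. After a right translation of $\nu$, which conjugates $\pi$, we have $\nu(P)=1$ and $\pi(G)\subset L$. Homomorphisms $G\to L$ are locally rigid, so they fall into countably many $L$-conjugacy classes. Thus a single $\pi$ serves for a set of components $\bar\nu$ of positive measure. The pairs $(\bar\nu,\nu)$ that it provides form a Borel set. By the Jankov--von Neumann theorem \cite[18.1]{Kechris} we can choose $\nu$ measurably in $\bar\nu$, and we obtain $\mu$ by integrating.
\end{proof}

\section{Structure of the invariant measures on $P$}
\label{section-measures}
\noindent
In this section $G$ is any non-compact simple group, and it acts on $P$ by the twisted action of some $\pi:G\to L$. Let $\cc\subset\zz$ be the subalgebra of $\pi(G)$-fixed vectors, and fix a Euclidean norm on $\zz$. For an invariant probability measure $\nu$ on $P$ put
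\[
\h(\nu)=\Big\{\xi\in\zz\ \Big|\ \int\tilde\xi f\,d\nu=0\text{ for all }f\in C_c^\infty(P)\Big\}.
\]
This is a subalgebra and a $G$-submodule, so it defines a $G$-invariant foliation of $P$. We say that $e^v$ \emph{preserves} $\nu$ if it maps $\nu|_{D_v}$ to $\nu|_{D_{-v}}$.

\begin{lemma}\label{lemma-invariance}
\begin{enumerate}
\item If $\xi\in\h(\nu)$, then $e^\xi$ preserves $\nu$.
\item If $\rr$ is a complement to $\h(\nu)$, then $e^v$ does not preserve $\nu$ for any sufficiently small non-zero $v\in\rr$.
\item If $v$ is fixed by some $u^i$, and $x$, $xe^v$ are generic for $\nu$, $\nu'$ respectively, then $e^v$ maps $\nu|_{D_v}$ to $\nu'|_{D_{-v}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), differentiate $\int f(pe^{t\xi})\,d\nu(p)$ in $t\in[0,1]$, with $f\in C_c^\infty(D_{-\xi})$. For (2), suppose that $e^{v_n}$ preserves $\nu$, with $v_n\to0$ and $v_n/|v_n|\to w\in\rr$. For $f\in C_c^\infty(P)$, the functions $(f(pe^{v_n})-f(p))/|v_n|$ have integral zero for large $n$ and converge uniformly to $\tilde wf$. So $w\in\h(\nu)$, which is absurd. For (3), note that $e^v$ commutes with $u^i$ by \eqref{eq-twist}, and compare the time averages of $f\in C_c(D_{-v})$ and $f\circ e^v\in C_c(D_v)$.
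\end{proof}

The next result is proved with Ratner's polynomial drift \cite{Ratner}, in the simple form available for semisimple groups \cite{Einsiedler}. The point is that the argument does not need complete vector fields.

\begin{proposition}\label{prop-Ratner}
\begin{enumerate}
\item The support of an ergodic invariant probability $\nu$ on $P$ is a single closed embedded leaf $Y$ of $\h(\nu)$. On $Y$, the measure $\nu$ is a constant multiple of the volume given by the parallelism, and $\h(\nu)$ is unimodular.
\item For every invariant probability $\mu$ there is such a leaf $Y$ for which $\bigcup_{c\in\cc}(Y\cap D_c)e^c$ has positive $\mu$-measure.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $p\mapsto\nu_p$ be the ergodic decomposition of $\mu$, chosen constant on orbits, and put $\h_p=\h(\nu_p)$. By Lusin's theorem there is a compact set $C_0$, with $\mu(C_0)>1-1/(20k)$, on which $\nu_p$ and $\h_p$ are continuous and each $p$ is generic for $\nu_p$. By the maximal ergodic theorem there is a compact set $C\subset C_0$ of positive measure with the following property: for $p\in C$, all $i$ and all $T>0$, we have $u^i_t*p\in C_0$ for at least $9/10$ of the times $t\in[0,T]$. In particular $\nu_p(C_0)>0$ for $p\in C$.

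Choose $\delta>0$ so that $\xi\mapsto pe^\xi$ embeds the $2\delta$-ball of $\zz$ for every $p\in C$. Call $\eta\in\h_p$ \emph{good for $p$} if $|\eta|<\delta$, $pe^\eta\in C$ and $\nu_{pe^\eta}=\nu_p$. Let $C_\delta$ consist of the $p\in C$ whose good vectors fill more than $9/10$ of the $\delta$-ball of $\h_p$. For each ergodic $\nu$, Lemma~\ref{lemma-invariance}(1) and the compactness of $C$ give $\nu\{p\in C\mid pe^\eta\notin C\}\to0$ as $\eta\to0$ in $\h(\nu)$. By Fubini's theorem, $\mu(C_\delta)>0$ if $\delta$ is small. Fix $p\in C_\delta$ in the support of $\mu|_{C_\delta}$, and a $G$-invariant complement $\rr$ to $\h_p$.

Let $p_n\to p$ in $C_\delta$. The plaques $\{p_ne^{\eta'}\mid\eta'\in\h_{p_n},\,|\eta'|<\delta\}$ converge in the $C^1$ sense to the plaque of $p$, which is transverse to $\rr$. Hence the equation $p_ne^{\eta'}=pe^\eta e^r$, with $r\in\rr$ small, defines a correspondence between $\eta$ and $\eta'$ that converges to the identity in the $C^1$ sense. For large $n$ it matches a good vector with a good vector. We obtain points $q_n,q_n'\in C$ on the two plaques with
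\[
q_n'=q_ne^{r_n},\quad r_n\in\rr,\quad r_n\to0,\qquad \nu_{q_n}=\nu_p,\quad\nu_{q_n'}=\nu_{p_n}.
\]

\emph{Claim: $r_n\in\cc$ for large $n$.} Otherwise, along a subsequence, some $u=u^i$ fixes no $r_n$. Choose $\varepsilon>0$ so that $C_0\subset D_v$ for $|v|\leq\varepsilon$, and so that Lemma~\ref{lemma-invariance}(2) applies to $\nu_p$ for $0<|v|\leq\varepsilon$. Let $T_n$ be the first positive time at which $|\pi(u_t)r_n|=\varepsilon$. Then $T_n\to\infty$. The polynomials $Q_n(s)=\pi(u_{sT_n})r_n$ have bounded degree and maximum norm $\varepsilon$ on $[0,1]$, so we may assume that they converge to a non-zero polynomial $Q$ with values in $\rr$. These values are fixed by $u$, since $\pi(u_t)Q_n(s)=Q_n(s+t/T_n)$.

For at least $8/10$ of the $s\in[0,1]$, both $u_{sT_n}*q_n$ and $u_{sT_n}*q_n'$ lie in $C_0$. Choose such values $s_n$ at a fixed distance from the zeros of $Q$. By \eqref{eq-twist}, in the limit we get points $x$ and $xe^v$ of $C_0$, where $v\in\rr$ is fixed by $u$ and $0<|v|\leq\varepsilon$. By continuity on $C_0$, both are generic for $\nu_p$. So $e^v$ preserves $\nu_p$ by Lemma~\ref{lemma-invariance}(3), contrary to the choice of $\varepsilon$. This proves the Claim.

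For large $n$ the sets $D_{\pm r_n}$ are thus $G$-invariant and contain $C_0$, so they are conull for $\nu_p$ and $\nu_{p_n}$. Lemma~\ref{lemma-invariance}(3) gives $\nu_{p_n}=(e^{r_n})_*\nu_p$. As the sequence $p_n$ was arbitrary, $\nu_{p'}\in\{(e^c)_*\nu_p\mid c\in\cc\}$ for all $p'\in C_\delta$ near $p$. Therefore (2) follows from (1).

Now let $\mu=\nu$ be ergodic. Then $e^{r_n}$ preserves $\nu$, so $r_n=0$ for large $n$. Thus the points of $C_\delta$ near $p$ lie on the leaf $Y$ through $p$, and $\nu(Y)>0$. For $g$ near the identity, the leaf $g*Y$ meets $Y$ in positive measure. So $Y$ is $G$-invariant and $\nu(Y)=1$. By Lemma~\ref{lemma-invariance}(1), $\nu$ is locally a right Haar measure on $Y$. Its density with respect to the volume of the parallelism is smooth and $G$-invariant, hence constant. It follows that $\h(\nu)$ is unimodular. Finally, a leaf of finite volume meets a relatively compact foliation box in finitely many plaques, so $Y$ is closed and embedded.
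\end{proof}

\section{Proof of the Main Theorem}
\label{section-proof}
\noindent
We fix $\pi$ and $\mu$ as in Proposition~\ref{prop-lift}. Apart from their existence, the rank of $G$ will be used only in Subsection~\ref{subsection-incomplete}.

\subsection{A leaf with open projection}
\begin{lemma}\label{lemma-open}
There is an ergodic invariant probability $\nu$ on $P$ with $\h(\nu)+\lf=\zz$.
\end{lemma}
\begin{proof}
Let $\nu$ be ergodic with leaf $Y$, and let $c\in\cc$ be such that $D_c$ meets $Y$. Then $D_c$ is $\nu$-conull, and $\nu_c=(e^c)_*\nu$ is invariant and ergodic. Its leaf contains $(Y\cap D_c)e^c$, so
\begin{equation}\label{eq-conjugate}
\h(\nu_c)\supset e^{-\ad(c)}\h(\nu).
\end{equation}
Put $\Psi(y,c)=\pr(ye^c)$. For the leaf in Proposition~\ref{prop-Ratner}(2), the image of $\Psi$ has positive volume. By Sard's theorem, $\Psi$ is a submersion at some $(y,c)$. As $\cc$ is a subalgebra, this gives $\h(\nu_c)+\cc+\lf=\zz$.

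Among the ergodic $\nu$ with $\h(\nu)+\cc+\lf=\zz$, choose one for which $\dim(\h(\nu)+\lf)$ is maximal. Let $Y$ be its leaf, let $y_0\in Y$, and let $\s\subset\cc$ be a complement to $\h(\nu)+\lf$. Suppose that $\s\neq0$. The restriction of $\Psi$ to $Y\times\s$ is a submersion near $(y_0,0)$. For small $c$, the measure $\nu_c$ also satisfies $\h(\nu_c)+\cc+\lf=\zz$, by \eqref{eq-conjugate}. By maximality, $\Psi(\cdot,c)$ has rank at most $d-\dim\s$. Hence $\ker d\Psi$ is tangent to the factor $Y$ near $(y_0,0)$. So there are a neighborhood $Y_0\times B$ of this point, with open image $O$, and a submersion $\sigma:O\to B$ with $\sigma(\Psi(y,c))=c$.

Let $\bar\nu_c$ be the projection of $\nu_c$ to $M$. It gives $\sigma^{-1}(c)$ mass at least $a=\nu(Y_0)>0$. By Fubini's theorem, for each $g\in G$ and almost every $x\in O$, the point $gx$ is generic for $\bar\nu_{\sigma(x)}$. Let $N>1/a$. Since there is a dense orbit, there are $g_1,\dots,g_N\in G$ and a non-empty open set of $x\in O$ for which the points $g_ix$ lie in distinct fibers of $\sigma$. For almost every such $x$, each $g_ix$ is generic for both $\bar\nu_{\sigma(x)}$ and $\bar\nu_{\sigma(g_ix)}$, so these measures are equal. Then $\bar\nu_{\sigma(x)}$ has mass at least $Na>1$, a contradiction.
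\end{proof}

Fix such a $\nu$, with leaf $Y$ and Lie algebra $\h$. Then $Y$ is closed in $F$, and $\pr$ is a submersion of $Y$ onto an open set $M_1\subset M$.

\begin{lemma}\label{lemma-K}
$Y\to M_1$ is a principal bundle for a compact group $K\subset L$ that centralizes $\pi(G)$. Every $G$-invariant tensor field has constant components in the frames of $Y$, and these frames have constant volume. There is a homomorphism $j:\g\to\h$, with image fixed by $K$, such that the twisted action on $Y$ is generated by the fields $-\widetilde{j(X)}$.
\end{lemma}
\begin{proof}
Let $K$ be the closed group of those $l\in L$ that centralize $\pi(G)$ and preserve $\nu$. The relative product of $\nu$ with itself over $M$ is an invariant probability measure of full support on $Y\times_MY$. By \eqref{eq-twist}, the map $(y,yl)\mapsto l$ is equivariant for conjugation by $\pi(G)$. So for almost every pair, $l$ centralizes $\pi(G)$ by Lemma~\ref{lemma-Borel}, and both $y$ and $yl$ are generic for $\nu$. Then $l\in K$, and by continuity this holds for every pair. Thus the fibers of $Y$ are $K$-orbits. Since $\nu$ is finite and $K$-invariant, $K$ is compact.

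The components of an invariant tensor and the volume of a frame are continuous equivariant functions on $Y$. So is the element of $\mathrm{Hom}(\g,\h)$ obtained by applying $-\omega$ to the generators of the twisted action. All of them are constant by Lemma~\ref{lemma-Borel}. The last one is $j$. It is a homomorphism because the generators of a left action form an anti-homomorphism, and $K$ fixes it because $K$ commutes with the twisted action.
\end{proof}

\subsection{The open set has no boundary}
Let $K^0$ be the identity component of $K$, with Lie algebra $\kk=\h\cap\lf$, and let $\widehat M=Y/K^0$, a finite cover of $M_1$. Locally, $Y$ is a Lie group whose left invariant fields are the $\tilde\xi$. The right invariant fields commute with $\kk$ and preserve $\omega|_Y$, so they are the natural lifts of local affine Killing fields of $\widehat M$. These Killing fields form a locally constant sheaf $\mathcal K$ on $\widehat M$, and their lifts span $TY$.

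\begin{lemma}\label{lemma-boundary}
$M_1=M$.
\end{lemma}
\begin{proof}
Otherwise there is a smooth curve $x:[0,1]\to M$ that lies in $M_1$ exactly for $t<1$. Lift it to a curve $y(t)$ in $Y$, for $t<1$. For $\xi\in\h$, let $Z_\xi$ be the continuation along the curve of the section of $\mathcal K$ whose lift equals $\tilde\xi$ at $y(0)$. At $y(t)$ its lift has $\omega$-value $A_t\xi$, where $A_t$ is an inner automorphism of $\h$.

Along any curve, the pair $(Z,\nabla Z)$ of an affine Killing field satisfies a linear differential equation whose coefficients are given by the velocity and the curvature. Hence $(Z_\xi,\nabla Z_\xi)$ extends continuously to $t=1$. So do the linear maps
\[
ev_t:\h\to T_{x(t)}M,\qquad\xi\mapsto Z_\xi(x(t)).
\]

\emph{Claim: $ev_1$ is onto.} Orient $M$ along the curve. Let $\theta:\h\to\R^d$ be the projection, whose kernel is $\kk$. The frames in $Y$ have constant volume, so $ev_t^*\vol$ is a fixed non-zero multiple of $A_t^*\theta^*\det$. Since $\h$ is unimodular, there is an isomorphism $\wedge^d\h^*\simeq\wedge^{\dim\kk}\h$ that commutes with the $A_t$. It takes $ev_t^*\vol$ to $A_t^{-1}w$, for a fixed generator $w$ of $\wedge^{\dim\kk}\kk$. The Killing form of $\h$ is negative definite on $\kk$, because $K$ is compact and acts faithfully on $\h/\kk\simeq\R^d$. So the quadratic form that it induces on $\wedge^{\dim\kk}\h$ takes one and the same non-zero value on all the vectors $A_t^{-1}w$. These vectors therefore do not tend to $0$. Thus $ev_1^*\vol\neq0$, which proves the Claim.

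Choose $Z_1,\dots,Z_d$ among the $Z_\xi$ so that they give a basis of $T_{x(t)}M$ for $t$ in some interval $[t_0,1]$. Write $x'(t)=\sum c_i(t)Z_i(x(t))$, with $c_i$ continuous on $[t_0,1]$. Let $z(t)$ be the frame along $x(t)$ that solves
\[
\nabla_{x'}z=\Big(\sum c_i\nabla Z_i\Big)z,\qquad z(t_0)=y(t_0).
\]
This linear equation has continuous coefficients on $[t_0,1]$, so $z(1)$ is a frame at $x(1)$. For $t<1$ the equation says that $z'$ is the same combination of the lifts of the $Z_i$, so $z(t)\in Y$. Since $Y$ is closed in $F$, we get $z(1)\in Y$, that is, $x(1)\in M_1$. This is a contradiction.
\end{proof}

Let $\widetilde H$ be the simply connected group with Lie algebra $\h$. It remains to prove the following.

\begin{proposition}\label{prop-complete}
There are a lattice $\widetilde\Gamma\subset\widetilde H$ and an open embedding $Y\to\widetilde\Gamma\backslash\widetilde H$, with conull image, that takes the fields $\tilde\xi$ to the left invariant fields. It is onto if $M$ is compact or complete.
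\end{proposition}

Indeed, let $H$ be the quotient of $\widetilde H$ that acts effectively on $\widetilde\Gamma\backslash\widetilde H$, and let $\Gamma$ be the image of $\widetilde\Gamma$. As $Y$ is dense, the connected subgroup of $H$ with Lie algebra $\kk$ is isomorphic to $K^0$, hence compact. By Lemma~\ref{lemma-K}, $G$ acts by $y\mapsto y\,j(g)^{-1}$, where $j:G\to H$ has image centralizing $K^0$. Inversion in $H$ then identifies $\widehat M$ with an open conull subset of $K^0\backslash H/\Gamma$, with the left action of $G$. The connection form is constant on the fields $\tilde\xi$, and invariant tensors have constant components, so they come from $H$-invariant objects on $K^0\backslash H$. This is the Main Theorem, with $K^0$ as the compact group.

\subsection{Case 1: $M$ is compact or complete}
If $M$ is compact then so is $Y$, and the fields $\tilde\xi$ are complete. If $M$ is complete, the sections of $\mathcal K$ are globally defined on the universal cover of $\widehat M$, and they are complete by \cite[Chapter~VI, Theorem~2.4]{KN}. Their flows generate a group that is transitive on the pullback of $Y$ and preserves each $\tilde\xi$. So the $\tilde\xi$ are again complete. By Palais' theorem \cite{Palais} they integrate to a transitive action of $\widetilde H$ on $Y$ with discrete stabilizers. Since $Y$ has finite volume, the stabilizers are lattices.

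\subsection{Case 2: $M$ is arbitrary}\label{subsection-incomplete}
We use higher rank and recurrence to integrate the fields almost everywhere. The same principle is used by Rodriguez Hertz and Wang \cite[Part~III]{RHW}.

Let $\xi_1,\dots,\xi_N$ be a basis of $\h$ made of weight vectors, with weights $\chi_i$, for a maximal $\R$-split abelian subalgebra $\mathfrak a\subset\g$. Let $Y_{im}$ be the open set of $y\in Y$ such that $ye^{s\xi_m}e^{t\xi_i}$ is defined for all $|s|,|t|\leq\varepsilon$. We fix $\varepsilon$ so that all these sets are non-empty. As $\dim\mathfrak a\geq2$, there is a non-zero $a\in\mathfrak a$ with $\chi_i(a)\geq0$ and $\chi_m(a)\geq0$. By \eqref{eq-twist}, the ergodic element $\exp(a)$ maps $Y_{im}$ into itself. Hence $Y_{im}$ is conull. In particular the flow of $\tilde\xi_i$, which preserves $\nu$, is complete almost everywhere. It defines a unitary group $(T_i(t)f)(y)=f(ye^{t\xi_i})$ on $L^2(Y)$.

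Let $\mathcal W$ be the dense space of $f\in L^2(Y)$ whose weak derivatives $\tilde\xi f$, $\xi\in\h$, are in $L^2(Y)$. Such an $f$ is absolutely continuous on almost every orbit of $\tilde\xi_i$, so $\frac d{dt}T_i(t)f=T_i(t)\tilde\xi_if$. Moreover, for $|t|\leq\varepsilon$,
\begin{equation}\label{eq-covariance}
T_i(t)\mathcal W\subset\mathcal W,\qquad\tilde\xi\,T_i(t)f=T_i(t)\,\widetilde{e^{-t\,\ad(\xi_i)}\xi}\,f.
\end{equation}
To see this, take $\xi=\xi_m$. The formula holds on the open set $Y\cap D_{t\xi_i}$ by the chain rule. Since $Y_{im}$ is conull, almost every short orbit segment of $\tilde\xi_m$ lies in this open set. So $T_i(t)f$ is absolutely continuous on almost every such segment, and the formula holds weakly on all of $Y$.

For $h=\exp(t_1\xi_1)\cdots\exp(t_N\xi_N)$ near the identity of $\widetilde H$, put $T(h)=T_1(t_1)\cdots T_N(t_N)$. By \eqref{eq-covariance}, for $f\in\mathcal W$ the map $h\mapsto T(h)f$ is $C^1$, and its derivative along the left invariant field $\xi$ is $T(h)\tilde\xi f$. Consequently $T(h\exp(t\xi_i))T_i(-t)f$ has derivative zero in $t$. So $T$ is a local homomorphism, and it extends to a continuous action of $\widetilde H$ on the measure algebra of $Y$.

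By Mackey's theorem \cite{Mackey}, this action is realized by a Borel right action on a probability space $Y'$, through a measure isomorphism $\Theta:Y\to Y'$. By Fubini's theorem, for almost every $y$ we have $\Theta(yh)=\Theta(y)h$ for almost every $h$ in a neighborhood of the identity whose size is locally uniform in $y$. Here $yh$ is given by the local flows. As $Y$ is connected, $Y'$ is essentially a single orbit $\widetilde\Gamma\backslash\widetilde H$, with $\widetilde\Gamma$ closed and of finite covolume. Also, $\Theta$ agrees almost everywhere with a smooth map that intertwines the vector fields. This map is a submersion and is injective on a conull set. So it is a local diffeomorphism, $\widetilde\Gamma$ is discrete, and the map is injective. This proves Proposition~\ref{prop-complete} and the Main Theorem.

\subsection{Lattices, and groups of rank one}
\begin{proof}[Proof of the Corollary]
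The suspension $M=(G\times N)/\Lambda$ has finite volume, a dense orbit and an invariant product connection. Let $Y\to M$ be the bundle constructed above. The projection of $TM$ onto the tangent spaces of the fibers $N$, along the orbits, is an invariant tensor. By Lemma~\ref{lemma-K}, the compact manifold $Y|_N$ is therefore parallelized by the fields of a fixed subalgebra $\h_0\supset\kk$. As in Case~1, each of its finitely many components is the quotient of a Lie group by a lattice. The twisted action of $\Lambda$ commutes with $K$, and by \eqref{eq-twist} it transforms the parallelism by automorphisms of $\h_0$. So the stabilizer of a component acts on it by affine maps, and we divide by $K^0$.
\end{proof}

\begin{remark}\label{remark-rank-one}
Let $\Lambda\subset G=\SO_0(n,1)$ be a torsion free cocompact lattice that surjects onto $\Z$ \cite{Millson}. Let it act on $\mathbb T^2$ through the powers of a hyperbolic automorphism with positive eigenvalues, which preserves a flat Lorentz metric. Then $G$ acts isometrically with a dense orbit on the compact complete manifold $(G\times\mathbb T^2)/\Lambda$. There is an invariant field of projections onto a line field along which the derivative of the action is unbounded. On a compact space $K\backslash H/\Gamma$, Lemma~\ref{lemma-Borel} shows that such projections commute with $\Ad(G)$, so that the derivative along their images is bounded. Hence the Main Theorem fails for this group.

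For $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$, Fisher and Hitchman \cite{FH} announced a cocycle superrigidity theorem that applies to compact manifolds. Granting it, Proposition~\ref{prop-lift} holds, and our proof gives the Main Theorem for these groups when $M$ is compact.
\end{remark}

\section{Isometric $\uSO_0(p,q)$-actions for low dimensional $M$}
\label{section-low}
\noindent
We now assume the hypotheses of the Low Dimension Theorem. They imply that $\dim(M)<2\dim(G)$. We use the orthogonal splitting and the form $\Omega$ from \cite{OQ}, but no extension of Killing fields.

By Lemma~\ref{lemma-Borel} and the dense orbit, $b(X,X')=\langle X^*,X'^*\rangle$ is a constant invariant form on $\g$. By the same lemma, the action is locally free at some point. A null orbit through that point would force $\dim(M)\geq2\dim(G)$. So $b\neq0$, and $b$ is non-degenerate. Thus $TM=T\OO\oplus V$, where $\OO$ is the foliation by orbits and $V=T\OO^\perp$. Let $\vartheta$ be the $\g$-valued $1$-form with kernel $V$ and $\vartheta(X^*)=X$. For sections $u,w$ of $V$, define $\Omega$ and $J_X\in\so(V)$ by
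\[
\Omega(u,w)=\vartheta([u,w])=-d\vartheta(u,w),\qquad\langle J_Xu,w\rangle=b(\Omega(u,w),X).
\]
Since the $X^*$ are Killing fields and $b$ is constant,
\begin{equation}\label{eq-Koszul}
\langle\nabla_{X^*}X'^*,u\rangle=0,\qquad\langle\nabla_uw,X^*\rangle=\tfrac12\langle J_Xu,w\rangle.
\end{equation}
If $\Omega$ vanished identically, $T\OO$ would be parallel. So $\Omega\neq0$ on a non-empty open set.

The next lemma is the infinitesimal part of the isotropy theorem of Zimmer and Gromov \cite{Zimmer-Lorentz,Gromov}.

\begin{lemma}\label{lemma-isotropy}
Given finitely many $G$-invariant tensor fields, for almost every $x$ there is a representation $\rho_x:\g\to\gl(V_x)$ such that $\ad\oplus\rho_x$, acting on $T_xM=\g\oplus V_x$, annihilates all of them.
\end{lemma}
\begin{proof}
Taking components in the frames of $V_x$, the tensors define a $\GL(v,\R)$-orbit $O_x$ in a $G\times\GL(v,\R)$-module, with $O_{gx}=gO_x$. Apply Lemma~\ref{lemma-Borel} to the spaces of polynomials of each bounded degree that vanish on $O_x$. For almost every $x$, the Zariski closure of $O_x$ is then $G$-invariant. Since $O_x$ is open in it, the stabilizer in $\g\oplus\gl(v,\R)$ of a point of $O_x$ projects onto $\g$. Levi's theorem gives $\rho_x$.
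\end{proof}

\begin{lemma}\label{lemma-rho}
We have $v=n$, and there is a constant $\lambda\neq0$ such that $X\mapsto J_{\lambda^{-1}X}$ is an isomorphism of Lie algebras $\g\to\so(V_x)$ for every $x$. Here $\lambda$ is real, or complex if $(p,q)=(3,1)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemma-isotropy} to the metric and $\Omega$. Where $\Omega_x\neq0$, the orthogonal module $V_x$ is non-trivial. We claim that it is an orthogonal sum $V_1\oplus W$, with $W$ trivial, $\dim V_1=n$ and $\rho_x(\g)=\so(V_1)$. If $v\leq n$, this follows by comparing $\dim\g$ with $\dim\so(V_x)$. If $n\geq10$, the only non-trivial irreducible $\so(n,\C)$-modules of dimension less than $2n$ are $\C^n$ and, for $n=10$, the half spin modules. The latter have dimension $16$ and are not self-dual, so they cannot occur.

The map $X\mapsto J_X$ is equivariant, so Schur's lemma gives $J_X=\rho_x(\lambda_xX)$ for a scalar $\lambda_x$. With $B$ the Killing form of $\g$, we obtain
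\[
\Tr(J_XJ_{X'})=\frac{B(\lambda_x^2X,X')}{n-2},\qquad[J_X,J_{X'}]=J_{\lambda_x[X,X']}.
\]
The form $\Tr(J_XJ_{X'})$ is constant on $M$, for the same reason as $b$. So it is non-degenerate, $J$ is injective everywhere, and $\lambda_x=\pm\lambda$ almost everywhere for some constant $\lambda\neq0$. The two closed sets on which the second identity holds with $\lambda$ and with $-\lambda$ are disjoint and cover $M$. So we may assume that $\lambda_x=\lambda$. Thus $\rho_x(X)=J_{\lambda^{-1}X}$ extends to a smooth family of representations on all of $M$, and $V_1$, $W$ are smooth subbundles.

We show that $W$ is parallel. For a section $w$ of $W$, let $S(u,w)$ be the component of $\nabla_uw$ orthogonal to $W$. Add the tensor $S$ to the list in Lemma~\ref{lemma-isotropy}. This does not change $\rho_x$, which is determined by $\Omega$. Then $S(\cdot,w)$ is a homomorphism of modules $\g\oplus V_1\oplus W\to\g\oplus V_1$. It vanishes on $W$. It vanishes on $\g$, by Schur's lemma and \eqref{eq-Koszul}. On $V_1$ it is a scalar $\kappa(w)$. In particular, using \eqref{eq-Koszul} again, $V_1$ is parallel along $W$.

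Now $w$ lies in the kernel of the closed form $d\vartheta$, so the Lie derivative of $d\vartheta$ along $w$ is zero. On $V_1$ this reads $\nabla_wJ_X=-2\kappa(w)J_X$. Since $\Tr(J_XJ_{X'})$ is a non-zero constant form, $\kappa=0$. Hence $W$ is parallel and non-degenerate, and weak irreducibility gives $W=0$.
\end{proof}

\begin{proof}[Proof of the Low Dimension Theorem]
Fix $x_0$ and put $V_0=V_{x_0}$, $\rho_0=\rho_{x_0}$. Comparing real ranks shows that $V_0$ has signature $(p,q)$, up to sign. The isometries $e:V_0\to V_x$ that intertwine $\rho_0$ and $\rho_x$ form a double cover of $M$, by Schur's lemma. Let $Y$ be one of its components. The group $G$ acts on $Y$ by $e\mapsto dg\circ e\circ\rho_0(g)^{-1}$. The fields $-X^*$, $X\in\g$, and $\tilde u_e=e(u)$, $u\in V_0$, form an equivariant parallelism of $Y$ by $\h=\g\oplus V_0$. In it, the metric and $\Omega$ are constant.

By Lemma~\ref{lemma-Borel}, at every point $(u,u')\mapsto\nabla_{\tilde u}\tilde u'$ is a homomorphism of modules $V_0\otimes V_0\to\h$. The module $\wedge^2V_0$ is isomorphic to $\g$, and $S^2V_0$ contains neither $\g$ nor $V_0$. Therefore $\nabla_{\tilde u}\tilde u=0$ and $[\tilde u,\tilde u']=\Omega(u,u')^*$. So our fields form a Lie algebra $\h$, in which $\g$ acts on $V_0$ by $\rho_0$. The bracket $\wedge^2V_0\to\g\simeq\so(V_0)$ is a non-zero multiple of
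\[
u\wedge u'\mapsto\langle u,\cdot\rangle u'-\langle u',\cdot\rangle u.
\]
This multiple is real even for $(p,q)=(3,1)$. Indeed, multiplication by $i$ is then the Hodge star up to sign, and the cyclic sum of $({*}(u\wedge u'))u''$ is a non-zero multiple of ${*}(u\wedge u'\wedge u'')$, which the Jacobi identity excludes. Thus $\h$ is $\so(p+1,q)$ or $\so(p,q+1)$.

The fields $X^*$ are complete. So are the $\tilde u$, either by compactness or because their orbits are geodesics. By Palais' theorem, $Y=H/\Gamma$ with $\Gamma$ discrete, and $\Gamma$ is a lattice because the volume is finite. Finally, by Schur's lemma the metric and the Killing form of $\h$ are proportional on each of the orthogonal summands $\g$ and $V_0$.
\end{proof}

\begin{remark}\label{remark-sharp}
Let $\Gamma$ be a torsion free cocompact lattice in $\SO_0(p+2,q)$. The manifold $\SO(2)\backslash\SO_0(p+2,q)/\Gamma$, with the metric given by the Killing form, carries an ergodic isometric $G$-action and has $v=2n$. Its complexified holonomy representation is that of the compact dual, which is irreducible by Kostant's theorem \cite[Chapter~X, \S5]{KN}. The complexification of an irreducible Euclidean representation has no proper non-zero non-degenerate submodule. So this manifold is weakly irreducible, and the bound $v<2n$ cannot be improved.
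\end{remark}

\appendix
\section{Facts on cocycles of Kazhdan groups}
\noindent
We refer to \cite{BHV} for property (T). Let $\Lambda$ be a finitely generated Kazhdan group acting ergodically on a probability space $(X,m)$ and preserving $m$. A cocycle $(A,b)$ into the affine group of a Euclidean space $V$ defines an action of $\Lambda$ on measurable maps $\phi:X\to V$, by
\[
(\gamma\phi)(\gamma x)=A(\gamma,x)\phi(x)+b(\gamma,x).
\]
Conjugating the cocycle by $\phi$ replaces $b(\gamma,x)$ with $(\gamma\phi-\phi)(\gamma x)$.

\begin{lemma}\label{lemma-tails}
If $A(\gamma,\cdot)$ is bounded for every $\gamma$, then there is a map $\phi$ such that $\log^+|\gamma\phi-\phi|$ is integrable for every $\gamma$.
\end{lemma}
\begin{proof}
Fix a finite symmetric generating set $\Sigma$, and a bound $C_0\geq2$ for the norms of $A(s,x)$, $s\in\Sigma$. Put $e(\phi,r)=\sum_{s\in\Sigma}m\{|s\phi-\phi|>r\}$.

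\emph{Claim: there is $C>1$ such that, whenever $e(\phi,r)\leq1/C$, some $\phi'$ satisfies $m\{\phi'\neq\phi\}\leq Ce(\phi,r)$ and $e(\phi',Cr)\leq e(\phi,r)/2$.}

Iterate the Claim, starting from $\phi=0$ and a large $r$. The resulting sequence is eventually constant at almost every point, and its limit satisfies $e(\phi,C^ir)=O(2^{-i})$. This gives the lemma.

Suppose that the Claim fails for $C=n$, with data $\phi_n$, $r_n$ and $0<\varepsilon_n=e(\phi_n,r_n)\leq1/n$. Let $d_n(\gamma,\gamma')=|\gamma\phi_n-\gamma'\phi_n|/r_n$, a function on $X$. Taking limits in $n$ along a non-principal ultrafilter, define
\[
\psi(\gamma,\gamma')=\lim_{t\to\infty}\lim_n\varepsilon_n^{-1}m\{d_n(\gamma,\gamma')>t\}.
\]
For $s\in\Sigma$, the numbers $d_n(s\gamma,s\gamma')(sx)$ and $d_n(\gamma,\gamma')(x)$ differ by a factor of at most $C_0$. Hence $\psi$ is left invariant, and it is finite by the triangle inequality.

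Let $B\subset\Lambda$ be finite and $\delta>0$. Let $N_n$ be the set where some $d_n(\gamma,\gamma')$, with $\gamma,\gamma'\in B$, lies in $(t,C_0t]$. If $t$ is large, then for ultrafilter-most $n$ we have $m(N_n)<\delta\varepsilon_n$, and the ratios defining $\psi$ on $B\times B$ are within $\delta$ of their limits. Outside $N_n$, the condition $d_n\leq t$ is an equivalence relation on $B$. For $a:B\to\R$ let $a_x$ be the function on the classes at $x$ obtained by summing $a$. If $\sum a=0$, then
\begin{equation}\label{eq-cnd}
\varepsilon_n^{-1}\int_{X\setminus N_n}\|a_x\|_2^2\,dm=-\sum_{\gamma,\gamma'}a(\gamma)a(\gamma')\psi(\gamma,\gamma')+O(\delta\|a\|_1^2).
\end{equation}
So $\psi$ is conditionally of negative type: $\psi(\gamma,\gamma')=\|\gamma o-\gamma'o\|^2$ for a point $o$ of a Hilbert space with an affine isometric action. By property (T) the orbit of $o$ is bounded, and its closed convex hull contains a fixed point. Hence, given $\eta>0$, there is a finitely supported probability $\tau$ on $\Lambda$ for which the main term of \eqref{eq-cnd} is less than $\eta$ for each $a=\tau-s\tau$, $s\in\Sigma$.

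Take $B=\{1\}\cup\supp(\tau)\cup\Sigma\,\supp(\tau)$ and $\delta=\eta$. Below, the constants $C_1,C_2,C_3$ depend only on $(\Lambda,\Sigma)$. We have
\[
\int_{X\setminus N_n}\|\tau_x-(s\tau)_x\|_2^2\,dm\leq C_1\eta\varepsilon_n.
\]
Let $f(x)=(\tau\times\tau)\{(\gamma,\gamma')\mid d_n(\gamma,\gamma')(x)>t\}$. If neither $x$ nor $s^{-1}x$ lies in $N_n$, then $\gamma,\gamma'\in\supp(\tau)$ are equivalent at $s^{-1}x$ exactly when $s\gamma,s\gamma'$ are equivalent at $x$. In that case
\[
f(x)=1-\|\tau_x\|_2^2,\qquad f(s^{-1}x)=1-\|(s\tau)_x\|_2^2.
\]
It follows that $\|f-f\circ s^{-1}\|_2^2\leq(4C_1+2)\eta\varepsilon_n$. The set $\{f\neq0\}$ has measure $O(\varepsilon_n)$, so $(\int f)^2\leq\frac12\|f\|_2^2$ for large $n$. The spectral gap given by property (T) and ergodicity now yields $\|f\|_2^2\leq C_2\eta\varepsilon_n$.

Define $\phi'$ by majority. If $x\notin N_n$ and some class not containing $1$ has $\tau$-mass greater than $3/4$, put $\phi'(x)=(\gamma\phi_n)(x)$, where $\gamma$ is the first element of that class in a fixed ordering of $B$. Otherwise put $\phi'(x)=\phi_n(x)$. Then $m\{\phi'\neq\phi_n\}=O(\varepsilon_n)$, with a constant independent of $n$.

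By Chebyshev's inequality, outside a set of measure $C_3\eta\varepsilon_n$ we have $x,s^{-1}x\notin N_n$, both $f(x)$ and $f(s^{-1}x)$ are less than $1/4$, and $\|\tau_x-(s\tau)_x\|_2<1/2$. At such a point, $\tau_x$ and $(s\tau)_x$ give mass greater than $3/4$ to the same class. Therefore $|s\phi'-\phi'|(x)\leq(C_0+1)tr_n$. If $\eta$ was chosen with $|\Sigma|C_3\eta<1/2$, then for large $n$ the map $\phi'$ satisfies the Claim with $C=n$. This contradiction completes the proof.
\end{proof}

\end{document}
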